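# On the hyperbolic Φ⁴₃ model on the whole space: global flow and invariance of the Gibbs measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the global dynamics of the renormalized defocusing cubic wave equation
$$\partial_t^2u+(1-\Delta)u=-\lambda u^3+\infty\cdot u,\qquad t\in\mathbb R,\quad x\in\mathbb R^3,$$
for initial data distributed according to an infinite-volume $\Phi^4_3$ Gibbs measure. For every coupling and every mass, we obtain a deterministic flow that preserves the measure, and we prove uniqueness among solutions at equilibrium. This answers a question of Barashkov and Laarne. The periodic case is due to Bringmann, Deng, Nahmod and Yue.

As in the work of Deya, Fukuizumi and Thomann on the parabolic model with harmonic potential, the diagrams are represented through the heat kernel, and the most singular one is constructed through its time primitive, which then serves as a Young integrator. Uniqueness follows from a comparison between scales, in which invariance replaces any expansion of the solution.

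## 1. Introduction

### 1.1. Motivation and main result

We study the equation
$$\Box u=-\lambda u^3+\infty\cdot u,\qquad \Box:=\partial_t^2+A,\quad A:=1-\Delta,\qquad (t,x)\in\mathbb R\times\mathbb R^3,\tag{1.1}$$
when $u(0)$ is a $\Phi^4_3$ field on the whole space and $\partial_tu(0)$ is an independent white noise. It describes a classical scalar field at positive temperature in the thermodynamic limit, which is the setting where the model has a phase transition. The data have regularity below $-\frac12$, do not decay, and are not Gaussian. The equation provides no damping.

Invariant measures for wave equations have been studied in many situations, often along the lines initiated by Bourgain [Bo]. The closest results are:

- the one-dimensional theory [MV], and the equation on $\mathbb T^2$ [OT];
- the radial equation on $\mathbb R^3$ [Xu];
- the infinite-volume dynamics on $\mathbb R^2$, with damping and noise [OTWZ] and without [BL];
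- quadratic and Hartree nonlinearities on $\mathbb T^3$ [GKO, OOT, Br];
- the cubic equation on $\mathbb T^3$, solved by Bringmann, Deng, Nahmod and Yue [BDNY].

Barashkov and Laarne [BL, Section 1.2] ask whether the last result extends to $\mathbb R^3$. To our knowledge this has remained open. The solutions of [BDNY] are limits of nonlocal Fourier truncations and rest on a representation of the periodic measure, so finite speed of propagation does not directly give the answer. Our proof does not use the periodic theorem.

Our starting point is an idea from Deya, Fukuizumi and Thomann [DFT]. They write the $\Phi^4_3$ diagrams as integrals of heat kernels, construct the delicate ones only after integration in time, and put them back into the equation as Young integrators. In their parabolic problem this is a technical convenience. For (1.1) it is forced, since even the Wick cube of the free field does not exist at a fixed time.

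Fix $\lambda>0$ and $m\in\mathbb R$. Identifying convolution operators with their kernels, set
$$P_s:=e^{-sA},\qquad C_s:=A^{-1}P_s,\qquad \mathfrak a_s:=C_s(0),\qquad \mathfrak b_s:=\int C_s^3 .$$
We use the same notation on the lattice $\mathbb L=(\epsilon\mathbb Z/\ell\mathbb Z)^3$, where $\ell\ge1$ and $\ell/\epsilon$ is even, with the nearest-neighbour Laplacian and $\int=\epsilon^3\sum$. Let
$$\nu_{\mathbb L}(du)\propto e^{-\frac12\langle u,Au\rangle-V(u)}du,\qquad V(u):=\int\frac\lambda4u^4+\frac12\big(m-3\lambda\mathfrak a_0+6\lambda^2\mathfrak b_0\big)u^2 .$$
Viewed as laws of periodic distributions on $\mathbb R^3$, these measures are tight (see [GH], or Proposition 4.1). Let $\nu$ be **any** limit point as $\epsilon\to0$ and $\ell\to\infty$, and let $\mu$ be the product of $\nu$ with the law of white noise. For $s\in2^{-\mathbb N}$, the regularized nonlinearity is
$$\mathcal N_s(u):=\lambda(P_su)^3+\big(m-3\lambda\mathfrak a_{2s}+6\lambda^2\mathfrak b_s\big)P_su .$$
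Finally, set $\|\psi\|_\star:=\|\psi\|_{L^1}+\|\nabla\psi\|_{L^1}+\|\psi\|_{L^\infty}$.

**Definition 1.1.** A *Gibbs solution* is a process $\mathbf u=(u,\partial_tu)\in C(\mathbb R;\mathscr S'\times\mathscr S')$ with the following two properties. First, $\mathbf u(t)$ has law $\mu$ for every $t$. Second, there are $\delta,C>0$ such that $\mathscr N(t):=\partial_tu(0)-\partial_tu(t)-\int_0^tAu$ satisfies
$$\Big\|\Big\langle\psi,\mathscr N(t)-\mathscr N(t')-\int_{t'}^t\mathcal N_s(u)\Big\rangle\Big\|_{L^2(\Omega)}\le Cs^\delta\|\psi\|_\star\tag{1.2}$$
for all $\psi\in\mathscr S(\mathbb R^3)$, $s\in2^{-\mathbb N}$ and $|t-t'|\le1$.

**Theorem 1.2.** *There is a measurable map $\mathbf u_0\mapsto(\Phi_t\mathbf u_0)_{t\in\mathbb R}$ with the following properties.*

*(i) Under $\mu$, the process $\mathbf u(t)=\Phi_t\mathbf u_0$ is a Gibbs solution with $\mathbf u(0)=\mathbf u_0$. For $\mu$-almost every $\mathbf u_0$, one has $u\in C(\mathbb R;\mathcal C^{-1/2-\eta}_{\rm loc})$ for all $\eta>0$, and*
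$$\Box u+\lim_{n\to\infty}\mathcal N_{2^{-n}}(u)=0\quad\text{in }\mathcal D'(\mathbb R\times\mathbb R^3).$$

*(ii) Each $\Phi_t$ preserves $\mu$, and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ holds $\mu$-almost everywhere.*

*(iii) Every Gibbs solution satisfies $\mathbf u(t)=\Phi_t\mathbf u(0)$ for all $t$, almost surely. Moreover, two Gibbs solutions on the same probability space coincide in the cone $\{|x|+10|t|<R\}$, almost surely on the event that their initial data coincide in $\{|x|<R\}$.*

*Remark 1.3.* We assume neither small coupling nor decay of correlations, and we do not need $\nu$ to be unique. The critical and low-temperature regimes are included.

*Remark 1.4.* Uniqueness is proved in the class of Definition 1.1, which is in the spirit of the energy solutions of [GJ, GP] and of the flows of [AF]. We do not prove convergence of Fourier truncations on $\mathbb R^3$. The speed $10$ in (iii) has not been optimized.

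### 1.2. The basis of the proof

We smooth $u$ by $P_s$ and add an independent Gaussian free wave. At a fixed time, the resulting field $\varphi_s$ is a semimartingale in the scale $s$, whose drift is given by an explicit polynomial $F_s(\varphi_s)$ up to a small error. This is the stochastic form of the Polchinski flow [BG, BBD], used with an approximate effective force as in Gubinelli and Meyer [GM]. In real time,
$$\Box\varphi_s+P_sF_s(\varphi_s)=\text{noise},$$
where the noise comes from the finer scales. It has two properties: it is almost centred given the current state $\mathbf x(t)=(\varphi_s,\partial_t\varphi_s)(t)$, and its time primitive is small.

Let $O(t,\mathbf x)$ be the value of a later observation, as predicted by the noiseless equation started from $\mathbf x$ at time $t$. Formally,
$$\tfrac{d}{dt}O(t,\mathbf x(t))=\langle w(t),\text{noise}(t)\rangle,$$
where $w(t)$ comes from the adjoint linearized equation and depends only on $\mathbf x(t)$. The first property of the noise disposes of the high frequencies of $w$, and the second of its low frequencies. The solution is therefore determined by its initial datum, provided $w$ has some positive regularity, with a norm bounded by a small power of $1/s$.

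### 1.3. Main difficulties raised by this scheme

(i) The nonlinearity diverges logarithmically at fixed time, so the compactness method of [AC, BTT] does not apply as it stands. We bound its primitive at one scale by a normal form, in which the much finer scales enter through a Young integral.

(ii) The linearized equation has the potential $:\!\varphi_s^2\!:$, of regularity $-1$, evaluated along a nonlinear flow. Between high frequencies we control it by a random operator bound of the type used in [DNY, BDNY]. One interaction is not small but is of size $\log(1/s)$, which is acceptable on short times as in Yudovich's argument [Yu].

(iii) This leaves the response of low frequencies to low frequencies, which contains the divergent resonances. We never compute it. We identify it with the response of the equation at a much coarser scale, and argue by induction on scales.

### 1.4. Outline of the paper

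- Section 2 fixes the setting.
- Section 3 states the stochastic estimates and deduces Theorem 1.2 from them.
- Section 4 treats the measure at a fixed time.
- Sections 5 and 6 treat the quadratic and the cubic diagram along the flow.
- Appendix A proves two deterministic lemmas on the linearized equation.

## 2. Setting and technical tools

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $[U]_p:=\sup_x\|U(x)\|_p$. Constants may depend on $\lambda,m,p$. Once a scale $s$ is fixed, we set $N:=s^{-1/2}$ and $P:=P_{s/2}$. We then write $U\prec\alpha$, or $U=O_\prec(\alpha)$, if $\|U\|_p\lesssim_{p,\varepsilon}N^\varepsilon\alpha$ for all $p<\infty$ and $\varepsilon>0$, uniformly in the remaining variables. The Littlewood–Paley blocks in $x$ are denoted by $Q_M$, $M\in2^{\mathbb N}$.

### 2.1. Bounds on the kernels

For $r\le1$, the kernel $p_r\ge0$ of $P_r$ satisfies, on $\mathbb R^3$ and uniformly on $\mathbb L$,
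$$\|p_r\|_{L^1}\le1,\quad\|p_r\|_{L^\infty}\lesssim r^{-3/2},\quad\||x|p_r\|_{L^1}\lesssim r^{1/2},\quad\|\nabla p_r\|_{L^1}\lesssim r^{-1/2}.\tag{2.1}$$
Thus $0\le C_r\lesssim r^{-1/2}$ and $\mathfrak b_r\lesssim\log\frac2r$. The kernels $\Gamma^j_s:=C_0^j-C_s^j=j\int_0^sp_rC_r^{j-1}dr$ satisfy
$$\|\Gamma_s^1\|_{L^1}\lesssim s,\qquad\|\Gamma^2_s\|_{L^1}+\||x|\Gamma_s^3\|_{L^1}\lesssim s^{1/2}.\tag{2.2}$$
On $\mathbb R^3$, the $L^1$ bounds at scale $s$ persist with any weight $e^{CN|x|}$.

Let $D=A^{1/2}$, $\omega=\langle\xi\rangle$, $c_t=\cos(tD)$ and $S_t=D^{-1}\sin(tD)$. For $t>0$, the kernel of $S_t$ is the uniform measure of mass $t$ on $\{|x|=t\}$, plus a bounded radial function supported in $\{|x|\le t\}$. Consequently, for $|t|\le1$, $S_t$ has total variation $O(|t|)$, and
$$\|c_tp_r\|_{L^1}\lesssim1+|t|r^{-1/2},\qquad\|c_tp_r\|_{L^\infty}\lesssim r^{-1}(|t|+r^{1/2})^{-1}.\tag{2.3}$$
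We denote by $\Box^{-1}$ the retarded inverse. For fixed $\xi$, the variables $\omega_1=\langle k\rangle$ and $\omega_2=\langle\xi-k\rangle$ give
$$dk=2\pi|\xi|^{-1}\omega_1\omega_2\,d\omega_1d\omega_2,\tag{2.4}$$
and for fixed $\omega_1$, the variable $\omega_2$ ranges over an interval of length at most $2\min(|k|,|\xi|)$.

### 2.2. The field and the force at a given scale

Let $(\zeta_r(t))_{0\le r\le1}$ be the centred Gaussian field with covariance $c_{t-t'}(C_{r\vee r'}-C_{r+r'})$. Then $\Box\zeta_r=0$, and for $r\ge\sigma$ the fields $\zeta_r-P_{r-\sigma}\zeta_\sigma$ are independent of $\zeta_\sigma$. Given $(u,\dot u)\sim\mu$ independent of $\zeta$, the *static family* is
$$\mathbf x_r=(\varphi_r,\pi_r):=\big(P_ru+\zeta_r(0),\,P_r\dot u+\partial_t\zeta_r(0)\big).$$
We call $\mu_r$ the law of $\mathbf x_r$. The family $(\pi_r)$ is Gaussian with covariance $P_{r\vee r'}$, and is independent of $(\varphi_r)$.

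Set $\phi_r^\tau:=c_\tau\varphi_r+S_\tau\pi_r$. Wick products of these fields are always taken with respect to $c_{\tau-\tau'}C_r$, which would be their covariance if $u$ were a free field.

The effective force is $F_r:=\lambda W_r+F_r'$, where $W_r(\phi):=\,:\!\phi^3\!:\,=\phi^3-3\mathfrak a_r\phi$ and
$$F'_r(\phi)(x):=(m+6\lambda^2\mathfrak b_r)\phi_x-\lambda^2\!\int\!\Big[3\Gamma^1_r:\!\phi_x^2\phi_y^3\!:+\,9\Gamma_r^2:\!\phi_x\phi_y^2\!:+\,6\Gamma_r^3\,(\phi_y-\phi_x)\Big]dy.\tag{2.5}$$
Here $\phi_x=\phi(x)$, and the kernels are evaluated at $x-y$. We abbreviate $F_r(\varphi_r)$ to $F_r$, and write $\mathrm DF_r$ for the differential.

### 2.3. Spaces adapted to the wave operator

For $\Lambda\ge1$ and $\eta=(\tau,\xi)$, let $\mathfrak m_\Lambda(\eta):=|\omega^2+(\Lambda+i\tau)^2|$. Let $X_\Lambda$ and $X_\Lambda^*$ be the spaces on $\mathbb R^4$ with norms $\|\mathfrak m_\Lambda^{\pm1/2}\widehat w\|_{L^2}$, and set $X:=X_1$. Factoring the symbol gives
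$$\mathfrak m_\Lambda\ge\Lambda\max(\Lambda,|\tau|+\omega),\qquad\mathfrak m_1\le\mathfrak m_\Lambda\le\Lambda^2\mathfrak m_1,\qquad\mathfrak m_\Lambda(\eta+\eta')\lesssim\langle\eta'/\Lambda\rangle^2\mathfrak m_\Lambda(\eta).\tag{2.6}$$
In particular, a cutoff that is smooth at scale $h$ and supported in a fixed ball acts on $X$ and $X^*$ with norm at most $h^{-C}$. The Cauchy–Schwarz inequality and Strichartz's estimate $\|e^{itD}f\|_{L^4(\mathbb R^4)}\lesssim\|f\|_{H^{1/2}}$ [St] give
$$X\subset C_t^{1/20}H_x^{2/5},\qquad\|Pw\|_{L^\infty}\lesssim N^{1+\varepsilon}\|w\|_X,\qquad\|Pw\|_{L^4}\lesssim N^\varepsilon\|w\|_X.\tag{2.7}$$

### 2.4. Young integrals

If $g,f\in C^{4/5}([0,1];L^4(\Omega))$, then Young's inequality [Yo] reads
$$\Big\|\int_0^tg\,df\Big\|_2\lesssim\|g\|_{C^{4/5}L^4(\Omega)}\,\|f-f(0)\|_{C^{4/5}L^4(\Omega)}.\tag{2.8}$$

## 3. Reformulation of the problem and wellposedness

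### 3.1. The stochastic inputs

For dyadic $\sigma>0$, Proposition 4.1 provides a stationary process $\varphi$ such that $(\varphi,\partial_t\varphi)(t)\sim\mu_\sigma$ and
$$\Box\varphi=-P_\sigma\big(F_\sigma(\varphi)+R\big),\qquad[R(t)]_p\lesssim\sigma^{1/4}\log\tfrac2\sigma.\tag{3.1}$$
We call it the *process at scale $\sigma$*, and we set $\mathscr N(t):=\int_0^t(F_\sigma(\varphi)+R)$. A Gibbs solution is regarded as a process at scale $\sigma=0$.

In both cases we take $\zeta$ independent of the process, and define
$$\varphi_r(t):=P_{r-\sigma}\big(\varphi(t)-\zeta_\sigma(t)\big)+\zeta_r(t),\qquad r\ge\sigma .$$
At each time, the states $\mathbf x_r(t)=(\varphi_r,\partial_t\varphi_r)(t)$ have the joint law of the static family, and
$$\Box\varphi_r=-P_r\,\partial_t\mathscr N.\tag{3.2}$$

The next three results are proved in Sections 4, 6 and 5 respectively.

**Lemma 3.1.** *Let $s\le r\le1$ and $2\le p<p'$. Let $\Gamma$ be a random function on $\mathbb R^3$ that depends only on $\mathbf x_r$, and set $\overline\Gamma(x):=\|\Gamma(x)\|_{p'}$. Then*
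$$\|\langle\Gamma,F_s-F_r\rangle\|_p\lesssim\big(\log\tfrac{2r}s\big)^{1/2}\,\|\overline\Gamma\|_{L^1\cap L^2}.$$

**Proposition 3.2.** *For a process at scale $\sigma\ge0$, dyadic $s\ge\sigma$ and $|t-t'|\le1$,*
$$\Big\|\Big\langle\psi,\mathscr N(t)-\mathscr N(t')-\int_{t'}^tF_s\Big\rangle\Big\|_8\lesssim s^{1/150}|t-t'|^{4/5}\|\psi\|_\star .$$
*The constant is uniform in $\sigma>0$.*

From now on, $q$ is a large integer, $h\in2^{-\mathbb N}$, and
$$N=h^{-q},\qquad s=N^{-2},\qquad L:=10^4 .$$
Statements hold for $h$ small enough, depending on $q$. **The exponents $C,C'$ in powers of $h$ never depend on $q$.** A quantity is *negligible* if it is $O(e^{C/h-cNh})$ for some $c>0$.

Let $\phi^\flat$ denote $\phi$ clipped to the interval $[-N/\log N,N/\log N]$, and set $\mathbf F(\phi):=P_sF_s(\phi^\flat)$. By (2.1) and (2.2), $\mathbf F$ is bounded, and it is Lipschitz for the supremum norm with constant $o(N^2)$. The *comparison equation* with forcing $j$ is
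$$\Box\varphi+\mathbf F(\varphi)=Pj.\tag{3.3}$$
We denote by $\Psi(t_0,\mathbf x;j)$ its solution for $t\ge t_0$ with initial state $\mathbf x$, where $j$ is supported in $\{t\ge t_0\}$. A forcing is *moderate* if $|\Box^{-1}j|\le N^{20}\langle x\rangle^{20}$ for $t\le1$.

Fix a smooth cutoff $\chi$ supported in $\{|t|,|x|\le1\}$ and equal to $1$ on $\{|t|,|x|\le\frac12\}$. Set $|\!|\!|w|\!|\!|^2:=\|w\|_X^2+h^{-1/2}\|w\|_{L^2}^2$. A solution $\varphi^0$ of (3.3) on $[-1,1]$, with forcing $j^0$, is *tame* if:

- **(T1)** $|Q_M\varphi^0|\le h^{-1/10}M^{1/2}\langle M/N\rangle^{-1}\langle x\rangle$ for all $M$;
- **(T2)** $\|\langle x\rangle^{-1}j^0\|_{L^2_tL_x^\infty}\le N^{-1/3}$;
- **(T3)** the operator $\mathcal V:=P\chi^2\mathrm DF_s(\varphi^0)P$ satisfies
$$|\langle\mathcal Vw,w'\rangle|\le\tfrac1{100}|\!|\!|w|\!|\!|\,|\!|\!|w'|\!|\!|+c_0\log N\,\|w\|_{L^2_tH_x^{1/2}}\|w'\|_{L^2_tH_x^{1/2}}.$$

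A state is *tame at time $t_0$* if it is the state at that time of a tame solution.

**Proposition 3.3.** *For a suitable constant $c_0$, the process at scale $s$ is tame with probability $1-O(N^{-100})$.*

### 3.2. The comparison equation near a tame solution

Let $\mathfrak t:=t+|x|/2$ and $\mathcal C_b:=\{t\ge0,\ \mathfrak t\le b\}$. All heights $b$ are smaller than a constant that depends on $q$ and is fixed in Appendix A. Let $\theta_b$ be smooth at scale $h$, equal to $1$ on $\{t\ge-h,\ \mathfrak t\le b\}$, and supported in $\{t\ge-2h,\ \mathfrak t\le b+h\}$. Let $\varrho_h$ be an even spatial mollifier supported in $\{|x|\le h/4\}$. The *kick* at $z'=(t',x')$ is $\varkappa_{z'}:=\delta_{t'}\otimes\varrho_h(\cdot-x')$.

Fix a tame $\varphi^0$, with state $\mathbf x$ at a time $t_0\ge0$. Let $\mathsf G$ be the retarded inverse of $\Box+\mathcal V$, acting on sources supported in $\{t\ge t_0\}$. Set
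$$\|\mathsf G\|_b:=\|\theta_b\mathsf G\theta_b\|_{X^*\to X},\qquad\mathsf g(z,z'):=(\varrho_h*\mathsf G\varkappa_{z'})(z).$$
Note that $\|\mathsf G\|_b=0$ for $b\le-2h$. The next two lemmas are proved in Appendix A.

**Lemma 3.4.** *There is an integer $C$ such that:*

*(a) $\|\mathsf G\|_{b'}\le h^{-C}(1+\|\mathsf G\|_b)$ whenever $b\le b'\le b+100h$;*

*(b) $\|\mathsf G\|_b\le h^{-C}\big(1+\sup\{|\mathsf g(z,z')|:\ z,z'\in\mathcal C_{b+10h},\ t\ge t'\ge t_0\}\big)$.*

**Lemma 3.5.** *Assume $\|\mathsf G\|_b\le B$, with $1\le B\le N^{1/20}$. There is a holomorphic, $2B$-Lipschitz map $Y$ from the ball $\{\|J\|_{X^*}<h^2B^{-2}\}$ of sources into $X$, such that*
$$\|Y(J)-\theta_b\mathsf G\theta_bJ\|_X\le h^{-2}B^3\|J\|_{X^*}^2 .$$
*It depends on $J$ only through $\theta_bJ$. If $j$ is moderate and $J=\chi(j-\mathbf 1_{t\ge t_0}j^0)$ lies in this ball, then $\Psi(t_0,\mathbf x;j)-\varphi^0-PY(J)$ is negligible on $\mathcal C_{b-h}$.*

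With $C$ from Lemma 3.4, set
$$C_1:=2C+1,\qquad\beta:=2C_1+20,\qquad\vartheta:=h^{1000\beta}.$$
Fix a height $a\ge h$. A *grid pair* is a pair $z,z'\in\vartheta\mathbb Z^4\cap\mathcal C_a$ with $t\ge t'\ge t_0$. A state $\mathbf x$ is *$B$-stable at time $t_0$* if, for all grid pairs, the response
$$\mathsf r_{z,z'}(t_0,\mathbf x):=\vartheta^{-1}\varrho_h*\big[\Psi(t_0,\mathbf x;\vartheta\varkappa_{z'})-\Psi(t_0,\mathbf x;0)\big](z)$$
is bounded by $B$ in absolute value.

**Corollary 3.6.** *Let $1\le B\le3h^{-\beta}$. Suppose that for each grid point $z'$ there are moderate forcings $j^\pm$ such that*
$$\|\chi(j^+-\vartheta\varkappa_{z'})\|_{X^*}+\|\chi j^-\|_{X^*}\le N^{-1/4},\qquad\big|\varrho_h*\big[\Psi(t_0,\mathbf x;j^+)-\Psi(t_0,\mathbf x;j^-)\big](z)\big|\le\vartheta B$$
*for all grid pairs $(z,z')$. Then $\|\mathsf G\|_{a+10h}\le h^{-C_1}B$. This applies in particular when $\mathbf x$ is $B$-stable.*

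*Proof.* We show that $\|\mathsf G\|_b\le3h^{-C}B$ for $b\le a-12h$, by induction in steps of $h$. If this holds at $b-h$, then Lemma 3.4(a) gives $\|\mathsf G\|_{b+20h}\le h^{-2\beta}$.

Apply Lemma 3.5 at height $b+20h$. For grid pairs in $\mathcal C_{b+11h}$, it gives
$$|\mathsf g(z,z')|\le B+O\big(h^{-7\beta}(\vartheta+\vartheta^{-1}N^{-1/4})\big).$$
By (2.7), the kernel $\mathsf g$ is $\frac1{20}$-Hölder there, with constant $h^{-3\beta}$. Hence $|\mathsf g|\le B+1$ on $\mathcal C_{b+10h}$ when $q$ is large, and Lemma 3.4(b) closes the induction. A last use of Lemma 3.4(a) concludes. ∎

### 3.3. Shadowing

An *observable* of order $\gamma$ and horizon $t^*$ is a sum of boundedly many terms,
$$O(t,\mathbf x;j)=\sum_i\big\langle\psi_i,\Psi(t,\mathbf x;j+j_i)(t^{(i)})\big\rangle,\qquad t\le t^*.$$
Here $t^{(i)}\ge t^*$, $\{t^{(i)}\}\times\operatorname{supp}\psi_i\subset\mathcal C_{a+h}$ and $\|\psi_i\|_{L^2}\le h^{-\gamma}$. The $j_i$ are moderate forcings supported in $\{t\ge t^*\}$, with $\|j_i\|_{X^*}\lesssim h^{10\beta}$. For example, $\mathsf r_{z,z'}$ is an observable with horizon $t'$.

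Call a state *good* if it is tame and $3h^{-\beta}$-stable. By Corollary 3.6 and Lemma 3.5, at a good state the following holds:

> **(H)** Up to a negligible error, $O(t,\mathbf x;j)$ is a holomorphic function of $\chi j$ on the ball of radius $h^{5\beta}$ of $X^*$, bounded by $h^{-C'}$.

**Proposition 3.7.** *Fix $\gamma$ and $k$, and let $q$ be large enough. Consider a process at scale $\sigma\le s^L$, write $\mathbf x(t)=\mathbf x_s(t)$, and set $t_l=t_0+lN^{-6}$. Let $O$ be an observable of order $\gamma$, and write $O(t):=O(t,\mathbf x(t);0)$.*

*Outside an event of probability $h^k$, the following is true. If $\mathbf x(t_0)$ is $B$-stable with $B\le2h^{-\beta}$, then all the states $\mathbf x(t_l)$, $t_l\le a$, are tame and $(B+1)$-stable, and*
$$\sup_{t_0\le t\le t^*}|O(t)-O(t_0)|\le h^k.$$

*Proof.* **Step 1: the forcing.** By (3.2), $\varphi_s$ solves (3.3) with $j=P_{s/4}\mathfrak n+\partial_tE$, where
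$$\mathfrak n:=P_{s/4}(F_s-F_{s^L}),\qquad E(t):=P\Big[\int_{t_0}^t\big(F_s(\varphi_s^\flat)-F_s+F_{s^L}\big)-\mathscr N(t)+\mathscr N(t_0)\Big].$$
Lemma 3.1 gives $\mathfrak n\prec N^{3/2}$. Since $\varphi_s\prec N^{1/2}$, the clipping contributes $O_\prec(N^{-100})$ to $E$. We use Propositions 3.2 and 3.3 together with Kolmogorov's criterion. On an event $\Omega_1$ of probability at least $1-N^{-1}$, all the $\mathbf x(t_l)$ are tame, and
$$|E|+|\nabla E|\le N^{-20}\langle x\rangle,\qquad\int_{t_l}^{t_{l+1}}\|\langle x\rangle^{-1}\mathfrak n\|_{L^\infty}\,dt\le N^{-4}.$$
For $t\in[t_l,t_{l+1}]$, the forcing $\mathbf 1_{[t_l,t]}j$ is then moderate, and its product with $\chi$ is $O(N^{-4})$ in $X^*$.

Let $\tau$ be the minimum of $t^*$ and the first $t_l$ at which the state is not good. We prove that for any prescribed $k'$, if $q$ is large,
$$\mathbb E\Big[\mathbf 1_{\Omega_1}\sup_{t_0\le t\le\tau}|O(t)-O(t_0)|\Big]\lesssim h^{k'}.\tag{3.4}$$
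This suffices. Indeed, apply (3.4) to $O$ and to the at most $\vartheta^{-8}$ responses, use Markov's inequality, and induct on $l$.

**Step 2: a first-order formula.** For $|y|\le1$, define
$$w(t,y):=N^{20}\big[O\big(t,\mathbf x(t);N^{-20}\delta_t\otimes p_{s/4}(\cdot-y)\big)-O(t)\big],$$
and set $w=0$ for $|y|>1$. The function $w(t)$ depends only on $\mathbf x(t)$.

Work on $\Omega_1$, with $t_l<\tau$ and $t\in[t_l,t_{l+1}\wedge\tau]$. Then
$$O(t,\mathbf x(t);j')=O\big(t_l,\mathbf x(t_l);\mathbf 1_{[t_l,t]}j+j'\big).$$
Let $\mathsf w_l\in X$ represent the derivative at $j=0$ of the function in (H), based at $t_l$. It has norm at most $h^{-C'}$ and is supported in $\{|x|\le\frac12\}$. Cauchy's estimates give
$$O(t)-O(t_l)=\int_{t_l}^t\langle P_{s/4}\mathsf w_l,\mathfrak n\rangle+O(h^{-C'}N^{-8}),\qquad\big\|\langle x\rangle^3\big(w(t)-P_{s/4}\mathsf w_l(t)\big)\big\|_{H}\le h^{-C'}N^{-4},$$
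where $H=L^2\cap L^{5/2}$. Summing over $l$, we get
$$O(t)-O(t_0)=\int_{t_0}^t\langle w,\mathfrak n\rangle+O(N^{-1}),\qquad\|w(t)\|_{L^{5/2}}\le h^{-C'}\qquad(t\le\tau).\tag{3.5}$$

Now let $\Gamma(t)$ be any function of $\mathbf x(t)$ supported in $\{|x|\le2\}$. Lemma 3.1, with $p=2$ and $p'=\frac52$, gives
$$\big\|\mathbf 1_{\{\|\Gamma(t)\|_{L^{5/2}}\le\alpha\}}\langle\Gamma(t),\mathfrak n(t)\rangle\big\|_2\le h^{-1}\alpha.\tag{3.6}$$
Together with (3.5), this shows that every observable satisfies
$$\big\|\mathbf 1_{\Omega_1\cap\{t\le\tau\}}\big(O(t)-O(t')\big)\big\|_2\le h^{-C'}(t-t')+O(N^{-1}),\qquad t'\le t.\tag{3.7}$$

**Step 3: high and low frequencies.** Let $\rho\gg\epsilon\gg d$ be powers of $h$, to be chosen in this order. Divide $[t_0,t^*]$ into at most $1/d$ intervals $[T_i,T_{i+1}]$ of length at most $d$. For $|y|\le1$, the expression
$$O_{i,y}:=\epsilon^{-1}\big[O\big(\cdot\,;\,\cdot+\epsilon\,\delta_{T_{i+1}}\otimes\varrho_\rho(\cdot-y)\big)-O\big]$$
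is an observable with horizon $T_{i+1}$, and its order does not depend on $d$. For $t\in[T_i,T_{i+1})$, set
$$\widetilde w(t):=\int_{|y|\le1}O_{i,y}(t)\,\varrho_\rho(\cdot-y)\,dy.$$
This is again a function of $\mathbf x(t)$.

In the situation of Step 2, (H) gives $\widetilde w(t)=\varrho_\rho*\varrho_\rho*\mathsf w_l(T_{i+1})+O(h^{-C'}\rho^{-3}\epsilon)$. By (2.7) and the embedding $H^{3/10}\subset L^{5/2}$,
$$\|w(t)-\widetilde w(t)\|_{L^{5/2}}\le h^{-C'}\big(\rho^{1/10}+\rho^{-3}\epsilon+d^{1/20}\big).$$
By (3.6), the contribution of $w-\widetilde w$ to (3.4) is at most $h^{k'}$ for suitable $\rho,\epsilon$ and all small $d$.

The contribution of $\widetilde w$ is
$$\sum_i\int_{|y|\le1}dy\int_{T_i\wedge t}^{T_{i+1}\wedge t}O_{i,y}(t')\,(\varrho_\rho*\mathfrak n)(t',y)\,dt'.$$
Replace $O_{i,y}(t')$ by $O_{i,y}(T_i)$. By (3.7) and $\varrho_\rho*\mathfrak n\prec\rho^{-3/2}$, this costs $h^{-C'}(d+N^{-1})$ in $L^1(\Omega)$, which fixes $d$. What remains involves only the time primitive of $\varrho_\rho*\mathfrak n$. By Proposition 3.2 and Kolmogorov's criterion, it is bounded in $L^1(\Omega)$ by $d^{-1}h^{-C'}s^{1/150}$, with the supremum over $t$ inside the norm. Taking $q$ large proves (3.4). ∎

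### 3.4. Stability at all scales

**Proposition 3.8.** *Let $q$ be large and $h_0\in2^{-\mathbb N}$ small. Set $a=h_0$, $h_n=h_0^{L^n}$ and $s_n=h_n^{2q}$. For every $n$, a state of law $\mu_{s_n}$ is $h_n^{-\beta}$-stable at time $0$ with probability at least $1-h_0^5$.*

*Proof.* For $n=0$, Lemma 3.4(a) gives $\|\mathsf G\|_{11h_0}\le h_0^{-C}$ for every tame solution. By Lemma 3.5, tame states are then stable.

For the induction step, unprimed symbols refer to level $n$, and $h'=h^L$, $s'=s^L$, $\vartheta'$, $\mathsf G'$ refer to level $n+1$. Let $\varphi^0$ be the process at scale $s'$, and let $\mathbf x(t)$ be its state at scale $s$. We show that outside an event of probability $h^6$, stability of $\mathbf x(0)$ implies stability of the initial state of $\varphi^0$. Summing over $n$ then concludes.

Fix a grid pair $(z,z')$ of level $n+1$. Its times are multiples of $N^{-6}$. Add $\vartheta'P_{s'/2}\varrho_{h'}(\cdot-x')$ to the velocity of $\varphi^0$ at time $t'$. Let $\varphi^1$ start from this shifted state, with the conditional law of the process at scale $s'$, independently of $\zeta$. The velocity is Gaussian with covariance $P_{s'}$ and is independent of the position. By the Cameron–Martin theorem, the law of $\varphi^1$ therefore has a density with respect to the stationary law, of $L^2$ norm at most $2$.

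Let $\mathbf x^1(t)$ be the state of $\varphi^1$ at scale $s$, built with the same $\zeta$. Let $O$ be the level-$n$ observable $(\varrho_{h'}*\Psi)(z)$, and take $k=10^5L\beta$. We apply Proposition 3.7 to $\varphi^0$ from time $0$, and to $\varphi^1$ from time $t'$. We also discard the events on which $\varphi^0$ or $\varphi^1$ is not tame, or on which $|\varrho_{h'}*(1-P_{s-s'})\varphi^i(z)|>N^{-1}$ for $i=0$ or $1$. The last event has probability $O(N^{-1})$ by Proposition 4.1(i). The union of all exceptional events, over all grid pairs, has probability less than $h^6$.

Assume that none of them occurs and that $\mathbf x(0)$ is $h^{-\beta}$-stable. Then $\mathbf x(t')$ is tame and $(h^{-\beta}+1)$-stable. The state $\mathbf x^1(t')$ results from it by a forcing of $X^*$ norm $O(\vartheta'h'^{-3/2})$. By Corollary 3.6 and Lemma 3.5 at level $n$, the state $\mathbf x^1(t')$ is $(h^{-\beta}+2)$-stable, and
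$$|O(t',\mathbf x^1(t');0)-O(t',\mathbf x(t');0)|\le\vartheta'h'^{-4}h^{-C_1-\beta}.$$
Both processes follow their predictions up to $2h^k\ll\vartheta'$, and $\zeta$ cancels in their difference. Hence
$$|\varrho_{h'}*(\varphi^1-\varphi^0)(z)|\le\vartheta'B',\qquad B':=h'^{-5}h^{-C_1-\beta}.$$

This is the hypothesis of Corollary 3.6 at level $n+1$. The two solutions are $\varphi^0$ and its concatenation with $\varphi^1$ at time $t'$, and their forcings are controlled by (T2). Thus $\|\mathsf G'\|_{a+10h'}\le h'^{-C_1}B'$. By Lemma 3.5, all the responses of the initial state of $\varphi^0$ are bounded by $h'^{-C_1-4}B'\le h'^{-\beta}$. ∎

### 3.5. Proof of Theorem 1.2

**Existence of a stationary Gibbs solution.** By Proposition 3.2 with $s=1$ and Mitoma's criterion [Mi], the processes $(\varphi,\partial_t\varphi)$ at scale $\sigma$ are tight in $C(\mathbb R;\mathscr S'\times\mathscr S')$ as $\sigma\to0$. Any limit $\mathbf u$ is stationary with marginal $\mu$.

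For fixed $s$, the fields $\varphi_s$ converge jointly in law to $P_su+\zeta_s$, locally uniformly with their space derivatives and with bounded moments. By Fatou's lemma, Proposition 3.2 holds for the limit. We take the conditional expectation given $\mathbf u$ and use (6.1) and (6.6) below. This gives (1.2).

Since the rate in (1.2) is summable, the nonlinearity converges almost surely in $\mathcal D'$. The regularity in (i) follows from $[Q_Mu]_p\lesssim M^{1/2}$ and $[Q_M\partial_tu]_p\lesssim M^{3/2}$, by Kolmogorov's criterion.

**Uniqueness.** Let $\mathbf u,\mathbf v$ be Gibbs solutions on the same space, and use the same $\zeta$ for both. Let $\Omega_0$ be the event that their data agree in $\{|x|<4h_0\}$.

Take finitely many pairs $(t,\psi)$, with $t$ a dyadic rational and $\{t\}\times\operatorname{supp}\psi\subset\mathcal C_{h_0}$. By Propositions 3.7 and 3.8, outside an event of probability $2h_0^5+o(1)$, both quantities $\langle\psi,\varphi_{s_n}(t)\rangle$ are within $o(1)$ of their predictions from time $0$, as $n\to\infty$. On $\Omega_0$, the two predictions differ by $o(1)$, by Lemma A.1. Letting $n\to\infty$ and exhausting a countable family of pairs, we obtain
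$$\mathbb P\big(\Omega_0\cap\{u\ne v\text{ in the interior of }\mathcal C_{h_0}\}\big)\le2h_0^5 .$$

Since $\mu$ is translation invariant, the same bound holds for the translates of the cone by $\frac{h_0}2\mathbb N\times h_0\mathbb Z^3$. A bounded region meets $O(h_0^{-4})$ of them. So outside an event of probability $O(h_0)$, equality of the states in a ball of radius $R'\le R$ propagates, in each time step $h_0/2$, to the ball of radius $R'-5h_0$. Letting $h_0\to0$ and reversing time proves the second assertion of (iii).

**The flow.** Take two copies of the stationary solution that are conditionally independent given their common initial datum. They coincide, so the conditional law of the solution given $\mathbf u_0$ is a Dirac mass. This defines $\Phi$, and proves (i) and (iii). Stationarity gives (ii). ∎

## 4. Preliminary stochastic material

### 4.1. The measure along the scales

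Stochastic differentials are taken in the direction of decreasing $r$, with $dr>0$. A random kernel $k$ has *size* $M$ if $\|k(x,y)\|_p\lesssim_p\kappa(x-y)$ for all $p$, with $\|\kappa\|_{L^1}\le M$.

**Proposition 4.1.** *The measures $\nu_{\mathbb L}$ are tight, and each limit point has the following properties.*

*(i) For $0\le r\le1$, one has $\|\langle g,\varphi_r\rangle\|_p\lesssim\|P_{r/2}g\|_{H^{-1}}+\sup_{|\xi|\le1}|\widehat g(\xi)|$.*

*(ii) The static family can be realized on a filtered space carrying independent cylindrical Brownian motions $\mathsf B,\mathsf B'$, in such a way that*
$$d\varphi_r=-P_rf_r\,dr+P_{r/2}\,d\mathsf B_r,\qquad d\pi_r=DP_{r/2}\,d\mathsf B_r',\qquad dF_r=-H_r\,dr+\mathrm DF_rP_{r/2}\,d\mathsf B_r.\tag{4.1}$$
*Here $f_r=F_r+R_r$ and, with $\mathsf l_r=\log\frac2r$,*
$$[R_r]_p\lesssim r^{1/4}\mathsf l_r,\qquad[F'_r]_p\lesssim r^{-1/4}\mathsf l_r,\qquad[H_r]_p\lesssim r^{-3/4}\mathsf l_r.\tag{4.2}$$
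*The kernels $\mathrm DF_rP_{r/2}$ and $\mathrm DF_r'P_{r/2}$ have sizes $r^{-1/2}$ and $\mathsf l_r$ respectively.*

*(iii) For every $\sigma\in(0,1]$, there is a stationary process satisfying (3.1).*

*Proof.* We work on $\mathbb L$ until Step 5, and we denote spatial averages by a bar.

**Step 1: a priori bounds.** The infrared bound [FSS] states that
$$\mathbb Ee^{\langle g,u\rangle}\le e^{\frac12\langle g,(-\Delta)^{-1}g\rangle}\qquad\text{whenever }\bar g=0.$$
The Lee–Yang theorem for $\phi^4$ [SG] and Newman's inequality [Ne] give $\mathbb Ee^{\theta\bar u}\le e^{\theta^2\mathbb E\bar u^2/2}$ for all real $\theta$. With $B_0:=1+\|\bar u\|_2$, it follows that
$$[\varphi_r-e^{-r}\bar u]_p\lesssim r^{-1/4},\qquad[\nabla\varphi_r]_p\lesssim r^{-3/4},\qquad[\varphi_r]_p\lesssim n_r:=B_0+r^{-1/4}.\tag{4.3}$$
By (2.1), (2.2) and (2.5), we get
$$[W_r]_p\lesssim n_r^3,\qquad[F_r']_p\lesssim rn_r^5\mathsf l_r,\tag{4.4}$$
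and the kernels $\mathrm DW_rP_{r/2}$ and $\mathrm DF'_rP_{r/2}$ have sizes $n_r^2$ and $rn_r^4\mathsf l_r$.

**Step 2: the equation in $r$.** Start from the Gaussian martingale $\varphi_r$ with covariance $C_{r\vee r'}$, and tilt its law by $e^{-V(\varphi_0)}$. The fields $\varphi_r-P_r\varphi_0$ are independent of $u=\varphi_0$, so the result is the static family.

Let $\mathcal F_r=\sigma(\varphi_{r'}:r'\ge r)$, and let $e^{-V_r}$ be the convolution of $e^{-V}$ with the Gaussian measure of covariance $C_0-C_r$. Girsanov's theorem gives the first equation in (4.1), with the martingale
$$f_r=\nabla V_r(\varphi_r)=\mathbb E[\nabla V(u)\,|\,\mathcal F_r].$$

Wick monomials have no Itô drift under the Gaussian law. Moreover $\partial_r\Gamma^j_r=jp_rC_r^{j-1}$, and
$$\mathrm DW_r[P_rW_r](x)=\int p_r\Big[3:\!\phi_x^2\phi_y^3\!:+\,18C_r:\!\phi_x\phi_y^2\!:+\,18C_r^2\phi_y\Big]dy .$$
The variation of the kernels in (2.5) therefore cancels the term $\lambda^2\mathrm DW_r[P_rW_r]$ in Itô's formula. This gives the last equation in (4.1), with
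$$H_r=\mathrm DF_r[P_rR_r]+\mathrm DF_r'[P_rF_r]+\lambda\,\mathrm DW_r[P_rF'_r].\tag{4.5}$$
Since $F_0=\nabla V$, we also have $R_s=-\mathbb E\big[\int_0^sH_r\,dr\,\big|\,\mathcal F_s\big]$.

**Step 3: the remainder.** Define $s_*$ by $s_*^{-0.26}=B_0$, so that $n_r\le2r^{-0.26}$ for $r\le s_*$. In this range, the last two terms of (4.5) are $O(r^{-5/6})$.

For the first term, we need a crude bound on $R_r$. From $\mathbb E[u|\mathcal F_r]=\varphi_r-(C_0-C_r)f_r$, we get
$$P_{r/2}f_r=\mathbb E\big[AP_{r/2}(1-P_r)^{-1}(\varphi_r-u)\,\big|\,\mathcal F_r\big].$$
Step 1 then gives $[P_{r/2}R_r]_p\lesssim r^{-2}$ for all $p$.

Split the kernel $k$ of $\mathrm DF_rP_{r/2}$ according to whether $|k|\le r^{-0.05}\kappa$, where $\kappa$ is its majorant. The exceptional part has size $r^{10}$ by Markov's inequality, and we pair it with the crude bound. This gives, with the same $p$ on both sides,
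$$[R_s]_p\lesssim\int_0^s\big(r^{-0.6}[R_r]_p+r^{-5/6}\big)dr .$$
On a fixed lattice, $[R_r]_p$ is bounded. Gronwall's lemma thus yields $[R_s]_p\lesssim1$ for $s\le s_*$.

**Step 4: the zero mode.** Integration by parts in the constant direction gives
$$\mathbb E[\bar\varphi_s(\bar u+\bar f_s)]=e^{-s}\ell^{-3}.$$
At $s=s_*$, we have $s^{-1/4}=B_0^{25/26}$. By (4.3), (4.4) and Step 3, it follows that $f_s=\lambda e^{-3s}\bar u^3+O(B_0^{3-1/26})$ in every $L^p$. Hence
$$(B_0-1)^4\le\mathbb E\bar u^4\lesssim B_0^{4-1/26},$$
so that $B_0\lesssim1$.

This proves the lattice form of (i), and tightness. It also gives $s_*\gtrsim1$. Since $f_r$ is a martingale, $[R_r]_p\lesssim1$ for all $r\le1$. Now $n_r\lesssim r^{-1/4}$, and (4.2) follows from (4.4) and (4.5).

**Step 5: the limit.** On $\mathbb L$, the Hamiltonian system $\Box\varphi=-P_\sigma\nabla V_\sigma(\varphi)$ is global and preserves the law of $(\varphi_\sigma,\pi_\sigma)$. It satisfies (3.1).

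For this process, and for the static family at scales $r\ge\sigma$, the fields and all their discrete space derivatives have uniformly bounded moments and Hölder moduli. Along a subsequence, they therefore converge in law, locally uniformly. The convergence is joint with that of the Brownian motions, and with that of $R$ in the weak topology of $L^p_{\rm loc}$.

The lattice heat kernels converge by the local limit theorem. By (2.2), the scales near $0$ contribute uniformly little to the kernel terms in (2.5). Hence the equations pass to the limit. Brownian increments remain independent of the past, and the bounds on $R$ persist almost everywhere by Fatou's lemma. The equation for $F_r$ follows from Itô's formula, as in Step 2. ∎

*Proof of Lemma 3.1.* Test the last equation of (4.1) against $\Gamma$, between the scales $r$ and $s$. The drift contributes $O(\|\overline\Gamma\|_{L^1})$. By the Hölder, Minkowski and Young inequalities, the bracket has $L^{p/2}(\Omega)$ norm $\lesssim\|\overline\Gamma\|_{L^2}^2\int_s^rd\rho/\rho$. The Burkholder inequality concludes. ∎

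In particular, for deterministic $g$ and $r\in[s,1]$,
$$\langle g,F_r\rangle,\ \langle g,f_r\rangle\prec\|g\|_{L^1\cap L^2}.\tag{4.6}$$

### 4.2. Wick monomials

Proposition 4.1 gives $[\phi_r^\tau]_p\lesssim r^{-1/4}$, and
$$d\phi_r^\tau=-c_\tau P_rf_r\,dr+P_{r/2}\,d\mathsf B_r^\tau,\qquad\mathsf B^\tau:=\cos(\tau D)\mathsf B+\sin(\tau D)\mathsf B'.\tag{4.7}$$

**Lemma 4.2.** *Let $2\le n\le5$ and $\Theta\ge1$, and assume $|\tau_i|\le\Theta s^{1/2}\le1$. Uniformly in the points $y_i$ and in $r\in[s,2s]$,*
$$\Big\langle\psi,:\!\prod_{i\le n}\phi_r^{\tau_i}(\cdot+y_i)\!:\Big\rangle\prec\Theta\,s^{1/2-n/4}\|\psi\|_{L^1\cap L^2}.$$

*Proof.* Apply Itô's formula from scale $1$ to scale $r$. By (2.3) and $[f_\rho]_p\lesssim\rho^{-3/4}$, the drift is bounded by $\Theta\|\psi\|_{L^1}\int_s^1\rho^{-(n+2)/4}d\rho$. The bracket is bounded by $\|\psi\|^2_{L^2}\int_s^1\rho^{-(n-1)/2}d\rho$. ∎

## 5. Second order diagram

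This section proves Proposition 3.3. For a potential $U$, set $\mathcal B_U(w,w'):=\int\chi^2U\,Pw\,Pw'$. When $\prec$ is applied to a bilinear form, it refers to the best constant in the inequality. We use the norm
$$|\psi|_{-1}^2:=\int|\widehat\psi(\tau,\xi)|^2\,\frac{\log(2+|\xi|)}{|\xi|^2}\,d\tau d\xi .$$

### 5.1. Two classes of potentials

**Lemma 5.1.** *(i) If $Q_MU(t,x)\prec M^{1/2}$, then $\mathcal B_U(w,w')\prec h^{1/8}|\!|\!|w|\!|\!|\,|\!|\!|w'|\!|\!|$.*

*(ii) Assume that $U(t,x)\prec N^5$, and that $\langle U,\psi\rangle\prec\alpha|\psi|_{-1}$ for deterministic $\psi$ supported in $\operatorname{supp}\chi$, with $\alpha\ge N^{-1}$. Then $\mathcal B_U(w,w')\prec\alpha\|w\|_X\|w'\|_X$.*

*Proof.* (i) Let the two arguments have spatial frequencies $K\le M$. Only the frequencies $\lesssim M$ of $\chi^2U$ contribute. We use Hölder's inequality with exponents $(8,\frac83,2)$, together with
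$$M^{1/2}\|Q_Mw'\|_{L^2}\lesssim\|w'\|_X,\qquad\|Pw\|_{L^{8/3}}\le\|w\|_{L^2}^{1/2}\|Pw\|_{L^4}^{1/2}\lesssim N^\varepsilon h^{1/8}|\!|\!|w|\!|\!|.$$
Because of the factors $P$, the dyadic sums cost only logarithms.

(ii) Absorb $\chi^2$ into $U$ and $P$ into $w,w'$. Decompose dyadically in the *space-time* frequency. By symmetry, it suffices to treat the pairs $(w_K,w'_{\ge K})$. The range $K>N^{20}$ is covered by the bound $\|U\|_{L^4}\|w_K\|_{L^2}\|w'_{\ge K}\|_{L^4}$.

For $K\le N^{20}$, take $g\in C_c^\infty(\mathbb R^4)$ with $\int g^3=1$, and set $g_z=g(K(\cdot-z))$. By (2.6),
$$\Big|\int Uw_Kw'_{\ge K}\Big|\lesssim K^4\int dz\,\|g_zU\|_{X_K^*}\,\big\|\langle\eta/K\rangle\widehat{g_zw_K}\big\|_{L^1}\,\|g_zw'_{\ge K}\|_{X_K}.$$
For $|\xi|\le N^{30}$, the hypothesis gives $\widehat{g_zU}(\eta)\prec\alpha K^{-2}(K+|\xi|)^{-1}$. Larger $\xi$ are controlled by $\|g_zU\|_{L^2}$. Since $\int\mathfrak m_K^{-1}d\tau\lesssim\omega^{-1}\log(2\omega)$, we obtain $\|g_zU\|_{X_K^*}\prec\alpha K^{-2}$. A grid of polynomial size extends this bound to the supremum over $z$.

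By the Cauchy–Schwarz inequality, Plancherel's theorem in $z$, and (2.6), the remaining integral (with its factor $K^4$) is $\lesssim K^2\|w_K\|_{L^2}\|w'_{\ge K}\|_{X_K}$. Finally, $\mathfrak m_K\lesssim K\mathfrak m_1$ when $|\eta|\gtrsim K$, and $K^{1/2}\|w_K\|_{L^2}\lesssim\|w\|_X$. ∎

### 5.2. The square of a Gaussian free wave

We use the noncommutative Khintchine inequality for the second chaos ([HP], [Pi, Section 9.8], after decoupling). Let $T=\sum T_{ik}:\!g_ig_k\!:$, with operator coefficients $T_{ik}=T_{ki}$ and independent standard Gaussians $g_i$. For $p\ge2$, the norm $\|T\|_{L^p(\Omega;S_p)}$ is bounded by $C_p$ times the largest Schatten norm $S_p$ of the four *flattenings* of $T$. These are the block operators obtained by assigning each of $i,k$ to the rows or to the columns.

Set $h_1:=h^{1/64}$. Choose smooth functions $e_l(t)$ at scale $h_1$, supported in intervals $[T_l,T_l+2h_1]$, with $\sum_le_l^2=1$ on $[-1,1]$.

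**Lemma 5.2.** *Let $Z$ be the Gaussian field with covariance $c_{t-t'}C_s$, and write $\widetilde w=\chi e_lPw$. With probability $1-O(N^{-200})$, for all $w,w'$,*
$$\Big|\int:\!Z^2\!:\widetilde w\widetilde w'\Big|\le h^{1/17}h_1^{-2}|\!|\!|w|\!|\!|\,|\!|\!|w'|\!|\!|+C\log N\,\|\widetilde w\|_{L^2H^{1/2}}\|\widetilde w'\|_{L^2H^{1/2}}.$$

*Proof.* Let $K_1=h^{-1/16}$ and $K_2=h^{-1/4}$. Denote by $\xi$, $\xi_1$ and $\xi_2$ the spatial frequencies of $\widetilde w$ and of the two factors $Z$. Set
$$\iota_i:=\mathbf 1\{|\xi+\xi_i|\le K_1,\ |\xi_1|\ge K_2,\ |\xi_2|\ge K_2\},\qquad i=1,2.$$
We split the form according to $1=(1-\iota_1-\iota_2)+(\iota_1+\iota_2)$.

**The first part.** The spectral measure of $Z$ is $\mathfrak s=c\,e^{-s\omega^2}\omega^{-2}\sum_\pm\delta(\tau\pm\omega)$. Put $\mathfrak w:=(\mathfrak m_1+h^{-1/2})^{-1}\le h^{1/2}$. We have $\mathfrak m_1^{-1}\lesssim\omega^{-1}\sum_\pm\langle\tau\pm\omega\rangle^{-1}$, so (2.4) gives
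$$\mathfrak s*\mathfrak w\lesssim\langle\xi\rangle^{-1}\log^2N,\qquad\mathfrak s*\mathfrak s*\mathfrak w\lesssim\log^3N.\tag{5.1}$$
Also, any ball of radius $K$ in $\xi$ has $\mathfrak s$-measure $O(K)$.

View the form as a function of $(\widetilde w,\widetilde w')$. A flattening divides the four frequencies into two groups, whose sums are opposite. By the Cauchy–Schwarz inequality, its squared operator norm is at most the supremum of the product of the two corresponding convolutions.

If both factors $Z$ are in the same group, this product is $O(h^{1/2}\log^3N)$. Otherwise, by symmetry, we group $\xi_1$ with $\xi$. The support of $1-\iota_1-\iota_2$ is then covered by three regions.

- If $|\xi+\xi_1|>K_1$, the norm is $O(K_1^{-1}\log^2N)$ by (5.1).
- If $|\xi_1|<K_2$ or $|\xi_2|<K_2$, one convolution is $O(K_2h^{1/2})$, and the norm is $O(h^{1/8}\log N)$.
- If $|\xi_1-\xi_2|\le2K_1$, Schur's test gives the norm $O(K_1h^{1/2})$.

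Multiplication by $\chi e_l$ costs $h_1^{-1}$ on each side. With the cutoffs and the factors $P$, all Hilbert–Schmidt norms are polynomial in $N$. Since $\|\cdot\|_{S_p}\le\|\cdot\|_{\rm op}^{1-2/p}\|\cdot\|_{S_2}^{2/p}$, the first part is $\prec h^{1/16}h_1^{-2}|\!|\!|w|\!|\!|\,|\!|\!|w'|\!|\!|$.

**The second part.** Let $\Pi_0$ be the projection on $\{|\xi|\le K_1\}$, and let $Z^\sharp$ be the part of $Z$ with $|\xi|\ge K_2$. The second part is twice the centred version of $\langle\Pi_0(Z^\sharp\widetilde w),\Pi_0(Z^\sharp\widetilde w')\rangle$.

Let $\chi_1(x)$ be a cutoff equal to $1$ on the unit ball. It suffices to bound by $C\log N$, for all $|t|\le1$ and also in expectation, the norm on $L^2(\mathbb R^3)$ of
$$\mathsf M_t:=\Pi_0Z^\sharp(t)\chi_1D^{-1}\chi_1Z^\sharp(t)\Pi_0 .$$
First,
$$\|\mathbb E\mathsf M_t\|\lesssim\sup_\xi\int\frac{e^{-s\langle k\rangle^2}\,dk}{\langle k\rangle^2\langle\xi+k\rangle}\lesssim\log N.$$
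Next, each entry of the Fourier kernel of $\mathsf M_t$ is a Gaussian quadratic form, with variance $\lesssim K_2^{-2}\sup_\xi\int\langle k\rangle^{-2}\langle\xi+k\rangle^{-2}dk\lesssim K_2^{-2}$. By hypercontractivity,
$$\|\mathsf M_t-\mathbb E\mathsf M_t\|_{S_2}\prec K_1^3K_2^{-1}=h^{1/16}.$$
The time derivative of $\mathsf M_t$ has polynomial moments, so this bound is uniform in $t$. ∎

### 5.3. The interaction term

By (4.6) and the form of the wave kernels, for $r\in[s,1]$ and $|t|\le1$,
$$Q_Mc_tP_rf_r\prec M^{3/2}e^{-crM^2},\qquad Q_MS_tP_sF_r\prec M^{1/2}e^{-csM^2}.\tag{5.2}$$
Integrate (4.7), and add and subtract an independent free wave of covariance $c_tC_1$. This gives
$$\phi_r^t=Z_r(t)+v_r(t),\qquad Q_Mv_r\prec M^{-1/2}e^{-csM^2},$$
where $Z_r$ is Gaussian with covariance $c_{t-t'}C_r$. The paraproduct decomposition then yields
$$Q_M\big(:\!(\phi_r^t)^2\!:-:\!Z_r(t)^2\!:\big)=Q_M(2Z_rv_r+v_r^2)\prec M^{1/2}.\tag{5.3}$$

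**Lemma 5.3.** *For $0<t\le1$, one has $\phi_s^t\cdot S_tP_sF_s=U_1(t)+U_2(t)$, where $U_1,U_2$ depend only on $\mathbf x_s$ and*
$$Q_MU_1(t)\prec(M/t)^{1/2},\qquad U_2\prec N^5,\qquad\langle U_2,\psi\rangle\prec|\psi|_{-1}$$
*for all $\psi$ supported in $(0,1]\times\{|x|\le1\}$.*

*Proof.* Apply Itô's formula to $\phi_r^t\cdot S_tP_sF_r$, from $r=1$ to $r=s$. Let $U_2$ be the martingale part and $U_1$ the rest, both conditioned on $\mathbf x_s$. Conditioning preserves the bounds, and the pointwise bound on $U_2$ is immediate.

**The martingale part.** Set $\mathsf K:=\int c_t\,\psi(t)\,S_t\,dt$. Its kernel is supported in a fixed ball. By (2.4),
$$\|D^{-1}\mathsf K\|_{S_2}^2\lesssim\sum_\pm\int\frac{d\xi}{|\xi|}\iint|\widehat\psi(\pm\omega_1\pm\omega_2,\xi)|^2\,\frac{d\omega_1d\omega_2}{\omega_1\omega_2}\lesssim|\psi|_{-1}^2,$$
because $\max(\omega_1,\omega_2)\ge|\xi|/2$.

The martingale coming from $d\varphi_r$ has bracket $\int\|P_{r/2}\mathsf KP_sF_r\|_{L^2}^2dr$. We apply (4.6) to each row of $P_{r/2}\mathsf K$. The bracket is then $\prec\int\|P_{r/2}\mathsf K\|_{S_2}^2dr\le\|D^{-1}\mathsf K\|_{S_2}^2$.

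The martingale coming from $dF_r$ is $\int\langle P_s\mathsf K^*\varphi_r,\mathrm DF_rP_{r/2}d\mathsf B_r\rangle$. We apply Proposition 4.1(i) to each column of $\mathsf K$. Its bracket is then $\prec\|D^{-1}\mathsf K\|_{S_2}^2\int_s^1dr/r$.

The terms involving the Gaussian field $\pi_r$ are bounded in the same way, with $\sin(tD)$ in place of $c_t$.

**The drift.** The value at $r=1$ is $O_\prec(1)$. We bound the other terms for fixed $r$. Their integration in $r$ costs a logarithm.

By (5.2) and the paraproduct decomposition, $Q_M(c_tP_rf_r\cdot S_tP_sF_r)\prec r^{-1}M^{1/2}$. By (4.2), $\phi_r^t\cdot S_tP_sH_r\prec r^{-1}$.

The cross bracket is the diagonal of the kernel $S_tP_s\,\mathrm DF_rP_rc_t$. By (2.3), the part $\mathrm DF_r'$ contributes $O_\prec(t\|c_tp_{r/2}\|_{L^\infty})=O_\prec(r^{-1})$. The remaining part is $3\lambda\,\kappa*:\!\varphi_r^2\!:$, with $\kappa:=(S_tp_s)(c_tp_r)$. This kernel is radial, and $\int|S_tp_s|\,|x|^{-1}dx\lesssim1$. Hence (2.3) gives
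$$\|\kappa\|_{L^1}\lesssim r^{-1},\qquad|\widehat\kappa(\xi)|\lesssim r^{-1}\langle t\xi\rangle^{-1}.$$
By (5.3), we may replace $\varphi_r$ by $Z_r(0)$. The field $:\!Z_r(0)^2\!:$ has spectral density $O(\langle\xi\rangle^{-1})$, so
$$Q_M\kappa*:\!Z_r(0)^2\!:\ \prec r^{-1}M\langle tM\rangle^{-1}\le r^{-1}(M/t)^{1/2}.\qquad∎$$

### 5.4. Proof of Proposition 3.3

Condition (T1) follows from Proposition 4.1(i) and Kolmogorov's criterion. Condition (T2) follows in the same way, since
$$j^0=P\big[F_s(\varphi^\flat)-F_s(\varphi)-R\big]\prec N^{-1/2}.$$

We turn to (T3). The kernel $\mathrm DF_s'P$ has logarithmic size. By the Cauchy–Schwarz inequality, its contribution is $\prec\|w\|_{L^2}\|Pw'\|_{L^4}\prec h^{1/4}|\!|\!|w|\!|\!|\,|\!|\!|w'|\!|\!|$.

It remains to treat the potential $3\lambda:\!\varphi^2\!:$. Let $\phi^\tau[t']$ be the free evolution, for a time $\tau$, of the state at time $t'$. Differentiating in $t'$ gives, for $t\ge T_l$,
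$$:\!\varphi(t)^2\!:\ =\ :\!\phi^{t-T_l}[T_l]^2\!:-\,2\int_{T_l}^t\phi^{t-t'}[t']\cdot S_{t-t'}P_s(F_s+R)(t')\,dt'.$$
We multiply this identity by $e_l(t)^2$ and sum over the $O(h_1^{-1})$ values of $l$.

In the first term, (5.3) and Lemma 5.1(i) allow us to replace each free wave by a Gaussian one. Lemma 5.2 and $\sum e_l^2=1$ then give the logarithmic term of (T3), with an error $O(h^{1/17}h_1^{-3})=o(1)$.

In the integral, the term containing $R$ is $O_\prec(1)$, and the singularity $(t-t')^{-1/2}$ of $U_1$ is integrable. Both are covered by Lemma 5.1(i). Tested against $\psi$, the contribution of $U_2$ is
$$\prec h_1\sum_l|\mathbf 1_{[T_l,T_l+2h_1]}\psi|_{-1}\lesssim h_1^{1/2}|\psi|_{-1}.$$
So Lemma 5.1(ii) applies with $\alpha=h_1^{1/2}$. Every error carries a positive power of $h$, and Markov's inequality concludes. ∎

## 6. Third order diagram

This section proves Proposition 3.2. We normalize $\|\psi\|_\star\le1$. Let $\widetilde F_s:=\lambda W_s+(m+6\lambda^2\mathfrak b_s)\varphi_s$ be the local part of $F_s$. By (2.2) and Lemma 4.2,
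$$\langle\psi,F_s-\widetilde F_s\rangle\prec s^{1/4}.\tag{6.1}$$
For the term containing $\Gamma^3_s$, we have moved the difference onto $\psi$.

For dyadic $s\in[\sigma,\frac12]$, define
$$\mathfrak d(s):=\sup_{\psi,\ |t-t'|\le1}\Big\|\int_{t'}^t\langle\psi,F_s-F_{2s}\rangle\Big\|_2 .$$
By Lemma 3.1, the same integral has $L^{32}$ norm $O(|t-t'|)$. Interpolation gives
$$\Big\|\int_{t'}^t\langle\psi,F_s-F_{2s}\rangle\Big\|_8\lesssim\mathfrak d(s)^{1/5}|t-t'|^{4/5}.\tag{6.2}$$

### 6.1. Estimate at one scale

**Lemma 6.1.** *Suppose that $\mathscr N=\int\mathcal M+E$, where the following two bounds hold.*

*(a) For $r\in\{s,2s\}$ and every function $\Gamma$ of $\mathbf x_r(t)$, with $\overline\Gamma(x)=\|\Gamma(x)\|_{16}$,*
$$\|\langle P_{r/2}\Gamma,\mathcal M(t)-F_r(t)\rangle\|_8\lesssim\log\tfrac2s\;\|\overline\Gamma\|_{L^1\cap L^2}.$$

*(b) For all $g\in\mathscr S$ and $|t-t'|\le1$, one has $\|\langle g,E(t)-E(t')\rangle\|_8\lesssim s^{10}|t-t'|^{4/5}\|g\|_\star$.*

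*Then $\mathfrak d(s)\lesssim s^{1/29}$.*

*Proof.* Let $\Theta=s^{-1/14}$ and $T=\Theta s^{1/2}$. For $\tau\in[0,T]$ and $r\in[s,2s]$, set $C_r^\tau:=c_\tau C_r$ and
$$I_r^\tau:=\langle\psi,:\!(\phi_r^\tau)^3\!:\rangle,\qquad J_r^\tau:=6\lambda\langle\psi,(C_r^\tau)^3*\varphi_s\rangle,\qquad\mathbf I^\tau:=I_s^\tau+J_s^\tau-I_{2s}^\tau-J_{2s}^\tau .$$
By (4.1), $\langle g,\varphi_r-\varphi_s\rangle\prec s^{1/4}\|g\|_{L^1\cap L^2}$. Together with (6.1) and (2.2), this gives
$$\langle\psi,F_s-F_{2s}\rangle=\lambda\mathbf I^0+O_\prec(s^{1/4}).\tag{6.3}$$

For any even kernel $k$, we claim that
$$3\langle\psi:\!(\phi_r^\tau)^2\!:,k*F_r\rangle=18\lambda\big\langle\psi,\big(k\,(C_r^\tau)^2\big)*\varphi_s\big\rangle+O_\prec\big(\Theta s^{-3/4}\|k\|_{L^1}\big),\tag{6.4}$$
and the same with $f_r$ in place of $F_r$. Indeed, (4.2) allows us to replace $F_r$ by $\lambda W_r$. We then expand the product by Wick's formula and apply Lemma 4.2 to the terms of degree $5$ and $3$.

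We use (6.4) with two kernels. For $k=c_\tau p_r=-\partial_rC_r^\tau$, the main term is $-\partial_rJ_r^\tau$. For $k=S_\tau p_r=-\partial_\tau C^\tau_r$, it is $-\partial_\tau J_r^\tau$.

**Step 1: variation in the scale.** By (4.7) and (6.4),
$$\mathbf I^\tau=\mathsf M^\tau+O_\prec(\Theta^2s^{1/4}),\qquad\mathsf M^\tau:=3\int_s^{2s}\langle\psi:\!(\phi_r^\tau)^2\!:,P_{r/2}\,d\mathsf B_r^\tau\rangle .$$
Itô's isometry, Wick's formula and Lemma 4.2 give
$$\mathbb E[\mathsf M^\tau\mathsf M^{\tau'}]=18\int_s^{2s}\big\langle\psi,\big(c_{\tau-\tau'}p_r\,(C_r^{\tau-\tau'})^2\big)*\psi\big\rangle dr+O_\prec(\Theta^2s^{1/2}).$$
By (2.3), $\|C_r^\tau\|_{L^\infty}\prec(|\tau|+s^{1/2})^{-1}$. The main term is therefore $\prec s^{1/2}(|\tau-\tau'|+s^{1/2})^{-1}$. Averaging in $\tau$ and $\tau'$, we obtain
$$\Big\|\frac1T\int_0^T\mathbf I^\tau d\tau\Big\|_2\prec\Theta^{-1/2}+\Theta^2s^{1/4}.\tag{6.5}$$

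**Step 2: variation in time.** We now evaluate these quantities along the process. By (3.2),
$$\partial_t\phi_r^\tau=\partial_\tau\phi_r^\tau-S_\tau P_r(\mathcal M+\partial_tE).$$
Hence $:\!(\phi_r^\tau)^2\!:(\cdot,x)$ has norm $O(s^{-2})$ in $C^{4/5}L^4(\Omega)$. For $r\in\{s,2s\}$, the chain rule and (6.4) give
$$\begin{aligned}\int_{t'}^t\partial_\tau(I_r^\tau+J_r^\tau)&=I_r^\tau\Big|_{t'}^t+3\int_{t'}^t\big\langle\psi:\!(\phi_r^\tau)^2\!:,S_\tau P_r(\mathcal M-F_r)\big\rangle\\&\quad+3\int_{t'}^t\big\langle\psi:\!(\phi_r^\tau)^2\!:,S_\tau P_r\,dE\big\rangle+O_\prec(T\Theta s^{-3/4}).\end{aligned}$$
We bound the first three terms on the right in $L^2(\Omega)$. The boundary term is $\prec\Theta s^{-1/4}$ by Lemma 4.2. The second term is $\prec Ts^{-1/2}$ by (a). The third is a Young integral, and it is $O(1)$ by (2.8), (b) and $\|S_\tau p_r\|_\star\lesssim s^{-2}$.

Integrating in $\tau$ gives
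$$\Big\|\int_{t'}^t(\mathbf I^\tau-\mathbf I^0)\Big\|_2\prec\Theta^3s^{1/4}.$$
Together with (6.3) and (6.5), this yields $\mathfrak d(s)\prec s^{1/28}$. ∎

### 6.2. Proof of Proposition 3.2

**The case $\sigma>0$.** We show by induction on $s$, starting from $s=\sigma$, that $\mathfrak d(s)\le s^{1/30}$ for $\sigma\le s\le s_0$, where $s_0$ does not depend on $\sigma$.

If $s^L<\sigma$, take $\mathcal M=F_\sigma+R$ and $E=0$. Otherwise take
$$\mathcal M=F_{s^L},\qquad E=\int R+\sum_{\sigma\le r<s^L}\int(F_r-F_{2r}).$$
In both cases, hypothesis (a) follows from Lemma 3.1 and (3.1). Hypothesis (b) follows from (6.2) and the induction hypothesis, since $L/150>10$. So $\mathfrak d(s)\le Cs^{1/29}$, with $C$ independent of $\sigma$ and $s$, and this closes the induction for small $s_0$.

For $s>s_0$, we simply have $\mathfrak d(s)\lesssim1$. Summing (6.2) over the scales gives the proposition.

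**The case of a Gibbs solution.** For $\rho\le r$, the conditional expectation of $\zeta_\rho$ given $(\zeta_{r'})_{r'\ge r}$ is $(1-P_\rho)(1-P_r)^{-1}\zeta_r$. Its moments at a point are $O(\rho r^{-5/4})$. Let $\mathcal G_r$ be the $\sigma$-field generated by $\mathbf u$ and $(\zeta_{r'})_{r'\ge r}$. Expanding the cube gives
$$\mathbb E[\widetilde F_\rho\,|\,\mathbf u]=\mathcal N_\rho(u),\qquad\big[\mathbb E[\widetilde F_\rho\,|\,\mathcal G_r]-\mathcal N_\rho(u)\big]_p\lesssim\rho^{1/2}r^{-5/4}.\tag{6.6}$$

Take $\mathcal M=\mathcal N_\rho(u)$, with $\rho$ a large power of $s$. Hypothesis (a) follows from Lemma 3.1, Jensen's inequality, (6.1) and (6.6). The same arguments show that $\langle\psi,\mathcal N_r-\mathcal N_{2r}\rangle$ has bounded moments. Interpolating with (1.2), as in (6.2), gives hypothesis (b).

Thus $\mathfrak d(s)\lesssim s^{1/29}$ for all $s$. By (6.2), the integrals $\int_0^tF_s$ converge at the required rate to a limit $\mathscr N'(t)$. By (6.1), (6.6) and (1.2), we have $\mathbb E[\mathscr N'(t)\,|\,\mathcal G_r]=\mathscr N(t)$ for every $r$. Letting $r\to0$ gives $\mathscr N'=\mathscr N$. ∎

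## Appendix A. Estimates on the linearized equation

### A.1. Green operators

Let $\Pi_1$ be a space-time mollifier at scale $h$, with nonnegative kernel supported in $\{h/2\le t\le h,\ |x|\le h/4\}$. Set $\Pi:=\Pi_1(\varrho_h*\cdot)$ and $\Pi':=1-\Pi$. The kernel of $\Pi$ is supported in the forward light cone.

Conjugation by $e^{-\Lambda t}$ turns $\Box$ into an isometry from $X_\Lambda$ to $X^*_\Lambda$, and it leaves $\mathcal V$ unchanged. The conjugate $\Pi'_\Lambda$ of $\Pi'$ has symbol bounded by $\min(2,Ch(|\eta|+\Lambda))$. By (2.6),
$$\|w\|_{L^2}\le\Lambda^{-1}\|w\|_{X_\Lambda},\qquad\|w\|^2_{L^2H^{1/2}}\le\Lambda^{-1}\|w\|^2_{X_\Lambda},\qquad|\!|\!|\Pi_\Lambda'w|\!|\!|\le3\|w\|_{X_\Lambda}.$$
Condition (T3) then gives two bounds from $X_\Lambda$ to $X_\Lambda^*$. The operator $\mathcal V$ has norm at most $\frac12$ for $\Lambda=1/h$. The conjugate of $\Pi'\mathcal V\Pi'$ has norm at most $\frac12$ for all $\Lambda\in[20c_0\log N,1/h]$.

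Neumann series therefore define the retarded inverses $\mathsf G$ and $\mathsf G_1$ of
$$\mathcal L:=\Box+\mathcal V\qquad\text{and}\qquad\mathcal L_1:=\Box+\Pi'\mathcal V\Pi'.$$
Between cutoffs at scale $h$ whose times differ by at most $T$, their norms from $X^*$ to $X$ are bounded by
$$h^{-C}e^{T/h}\quad\text{for }\mathsf G,\qquad h^{-C}N^{20c_0T}\quad\text{for }\mathsf G_1.\tag{A.1}$$
We require all cone heights to be at most $(100(1+c_0)q)^{-1}$. The second bound is then $h^{-C}$. By (T3), $\mathcal V$ itself has norm at most $h^{-C}$ from $X$ to $X^*$.

### A.2. Approximate causality

Let $\mathfrak u=t+g(x)$, where $g\ge0$ is $\frac34$-Lipschitz. Conjugate all operators by $e^{-N\mathfrak u}$. The kernel of $\Box^{-1}$ then has total variation $O(N^{-2})$. The operator $\Pi$ remains bounded on $L^2$. By (T1), $\mathcal V$ has norm at most $N^{3/2}$ on $L^2$.

Hence $\mathsf G=\Box^{-1}-\Box^{-1}\mathcal K\Box^{-1}$, where $\mathcal K=\mathcal V(1+\Box^{-1}\mathcal V)^{-1}$ has polynomial norm on the weighted $L^2$ space. The same holds for $\mathsf G_1$. Since $\Box^{-1}$ is exactly causal, we obtain:

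> **(C)** For $\mathsf G$, $\mathsf G_1$ and $\mathcal V$, an input supported in $\{\mathfrak u\ge c+h/2\}$ has a negligible effect in $\{\mathfrak u\le c\}$, for bounded $c$.

The nonlinear version is the following.

**Lemma A.1.** *Suppose that $\varphi-\varphi'=e-\Box^{-1}\mathbf 1_{t\ge t_0}[\mathbf F(\varphi)-\mathbf F(\varphi')]$, and that $|e|\le e^{C/h}e^{N(\mathfrak t-b)}$ for $t_0\le t\le1$. Then $\varphi-\varphi'$ is negligible on $\mathcal C_{b-h/2}$.*

*Proof.* The map $\mathbf F$ is Lipschitz with constant $o(N^2)$ also for the norm $\sup e^{-N\mathfrak t}|\cdot|$. In this norm, $\Box^{-1}$ is $O(N^{-2})$. The norm of $\varphi-\varphi'$ is finite because $\mathbf F$ is bounded. It is therefore at most twice the norm of $e$. ∎

The hypothesis on $e$ holds, in particular, when $e$ is the image under $P$ or $P_s$ of a distribution of polynomial size that vanishes on $\mathcal C_b$.

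### A.3. Proof of Lemma 3.4

(a) Let $w=\mathsf G\theta_{b'}j$, with $\|j\|_{X^*}=1$, and let $\theta=\theta_{b-2h}$. By (C),
$$\|\theta w\|_X\le h^{-C}(1+\|\mathsf G\|_b).$$
We have $(1-\theta)w=\mathsf Gj'$, where $j':=\theta_{b'}j-\mathcal L(\theta w)$ obeys the same bound in $X^*$. Moreover, $\theta_{b-4h}j'=\theta_{b-4h}\mathcal V(1-\theta)w$ is negligible. By (C), it remains to bound $\theta_{b'}\mathsf G(\theta_{b'+2h}-\theta_{b-4h})$.

Use a partition of unity into cubes of side $h$. Let $(t,x)$ and $(t',x')$ be the centres of an output cube and a source cube. Then $\mathfrak t(t,x)-\mathfrak t(t',x')\le110h$.

If $t-t'\le400h$, we use (A.1). Otherwise $|x-x'|\ge2(t-t')-220h$, so that $\frac34|x-x'|\ge t-t'+35h$. In that case the contribution is negligible, by (C) with $g=\frac34|\cdot-x|$.

(b) Since $\Pi$ commutes with $\Box$,
$$\mathcal L_1-\Pi'\mathcal L=(\Box-\Pi'\mathcal V)\Pi,\qquad\mathcal L_1-\mathcal L\Pi'=\Pi(\Box-\mathcal V\Pi').$$
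Set $\mathsf A:=\mathsf G_1(\Box-\Pi'\mathcal V)$ and $\mathsf A':=(\Box-\mathcal V\Pi')\mathsf G_1$. The two identities give $\mathsf G=\mathsf G_1\Pi'+\mathsf A\Pi\mathsf G$ and $\mathsf G=\Pi'\mathsf G_1+\mathsf G\Pi\mathsf A'$. Therefore
$$\mathsf G=\mathsf G_1\Pi'+\mathsf A\Pi\Pi'\mathsf G_1+\mathsf A\,(\Pi\mathsf G\Pi)\,\mathsf A'.$$

Multiply by $\theta_b$ on both sides. By (C), we may insert the cutoffs $\theta_{b+2h},\dots,\theta_{b+8h}$ between the successive factors, from left to right. Every factor other than $\theta_{b+4h}\Pi\mathsf G\Pi\theta_{b+6h}$ then has norm at most $h^{-C}$. Finally, $\Pi\mathsf G\Pi$ is the integral operator with kernel $\mathsf g$, composed on both sides with the smoothing operator $\Pi_1$. This gives (b). ∎

### A.4. Proof of Lemma 3.5

Define
$$\mathcal Q(y):=P\chi^2\big[F_s(\varphi^0+Py)-F_s(\varphi^0)\big]-\mathcal Vy .$$
This is a polynomial whose terms have degrees $2$ to $5$. We claim that their multilinear norms from $X$ to $X^*$ are at most $h^{-1/2}$. Test against an element of $X$, and let $y_i$ denote functions of the form $Py$ with $\|y\|_X\le1$.

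The term $\int\chi^2y_1y_2y_3y_4$ is $O(N^\varepsilon)$ by (2.7). For $\int\chi^2\varphi^0y_1y_2y_3$, we use (T1) and the bound $\|Q_M(y_1y_2y_3)\|_{L^1}\lesssim N^\varepsilon M^{-1/2}$. The latter is obtained by placing a factor of frequency $\gtrsim M$ in $L^2$, and the other two in $L^4$.

The terms containing $\Gamma^1_s$ have a kernel of mass $O(N^{-2})$ and at most six factors. Those containing $\Gamma_s^2$ have a kernel of mass $O(N^{-1})$ and at most four factors. We place up to four of the $y_i$ in $L^4$ and all other factors in $L^\infty$, using (2.7) and (T1). A Wick contraction replaces two factors by $O(N)$. This proves the claim.

By the contraction principle, the equation
$$Y=\theta_b\mathsf G\theta_b\big(J-\mathcal Q(Y)\big)$$
has a unique small solution $Y(J)$, which is holomorphic and satisfies the stated bounds.

It remains to identify this solution when $J$ is real. Set $y:=\mathsf G\theta_b(J-\mathcal Q(Y))$, so that $Y=\theta_by$. By (A.1), $\|y(t)\|_{L^2}\le e^{C/h}$ for $t\le1$. For $t\ge t_0$, the function $\varphi':=\varphi^0+Py$ satisfies
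$$\Box\varphi'+\mathbf F(\varphi')=Pj-P(1-\theta_b)(j-j^0)+\mathcal E,$$
where
$$\mathcal E:=\mathbf F(\varphi')-\mathbf F(\varphi^0)-P\big[\mathcal Vy+\theta_b\mathcal Q(\theta_by)\big].$$

On $\mathcal C_{b-h/2}$, all the cutoffs equal $1$. The clipping is inactive there, because $|PY|\lesssim h^2N^{1+\varepsilon}$. So $\mathcal E$ consists only of contributions from outside this cone, carried by kernels with Gaussian tails at scale $1/N$. Hence $|\mathcal E|\le e^{C/h}e^{N(\mathfrak t-b+h/2)}$.

The function $\Box^{-1}(1-\theta_b)(j-\mathbf 1_{t\ge t_0}j^0)$ vanishes on $\mathcal C_b$, and it has polynomial size because $j$ is moderate. Lemma A.1, at height $b-h/2$, now shows that $\Psi(t_0,\mathbf x;j)-\varphi'$ is negligible on $\mathcal C_{b-h}$. So is $Py-PY$. ∎
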